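\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\A}{\mathbb A}
\newcommand{\E}{\mathbb E}
\newcommand{\CC}{\mathcal C}
\newcommand{\M}{\mathcal M}
\newcommand{\UU}{\mathcal U}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\e}{\varepsilon}
\newcommand{\ug}{\underline g}
\newcommand{\uh}{\underline h}

\title{Coxeter groups with locally $n$-connected boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine, for every $n$, which finitely generated Coxeter groups have a locally $n$-connected CAT(0) boundary. The answer is a connectivity condition on finitely many subcomplexes of the nerve, and it does not depend on the CAT(0) space on which the group acts geometrically. In particular we characterise the Coxeter groups whose boundaries are absolute neighbourhood retracts. As an application, we give for each $n\geq1$ a Coxeter group all of whose CAT(0) boundaries are homeomorphic to the $n$-dimensional Menger compactum.
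\end{abstract}
\maketitle

\section{Introduction}

A group can act geometrically on CAT(0) spaces with non-homeomorphic visual boundaries \cite{CK}. The shape of the boundary depends only on the group, and for a Coxeter group its connectivity can be read off from the nerve \cite{DM}. Local properties of the boundary are not shape invariants, and they are much less well understood. One would like to know which Coxeter groups have locally connected, locally simply connected or locally contractible boundary, and whether this depends on the CAT(0) space. We answer these questions.

A space is \textbf{locally $n$-connected} if every neighbourhood $V$ of a point contains a neighbourhood $V'$ such that, for $k\leq n$, every map from the $k$-sphere to $V'$ extends to a map from the $(k+1)$-disc to $V$. Let $(W,S)$ be a Coxeter system with $S$ finite. Its \textbf{nerve} $L$ is the simplicial complex of non-empty spherical subsets of $S$. For $F\subset S$, we write $L-F$ for the full subcomplex spanned by $S\setminus F$. The remaining terminology is explained in Section~\ref{sec:prelim}.

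\begin{thm}\label{thm:main}
Let $W$ act properly and cocompactly by isometries on a proper CAT(0) space $X$, and let $n\geq0$. Then $\partial X$ is locally $n$-connected if and only if the following holds.
\begin{enumerate}
\item[$(C_n)$] The complex $L-(I\cup D)$ is $n$-connected whenever $T\subset S$ is irreducible and non-spherical, $I\subset T$ is non-empty and spherical, and $D\subset T^\perp$.
\end{enumerate}
In particular, if one CAT(0) boundary of $W$ is locally $n$-connected, then all of them are.
\end{thm}

We single out the two extreme cases.

\begin{cor}\label{cor:ANR}
The boundary $\partial X$ is an absolute neighbourhood retract if and only if all the complexes $L-(I\cup D)$ above are contractible. This holds whenever $L$ is a PL sphere.
\end{cor}

\begin{cor}\label{cor:LC}
The boundary $\partial X$ is locally connected if and only if no set $I\cup T^\perp$, with $I$ and $T$ as above, separates $L$. In particular, all CAT(0) boundaries of bipolar Coxeter groups, in the sense of \cite{CP}, are locally connected.
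\end{cor}

Earlier criteria concern the case $n=0$. Mihalik and Ruane \cite{MR} found splittings which obstruct local connectedness. Mihalik, Ruane and Tschantz \cite{MRT} proved local connectedness for one-ended right-angled Coxeter groups with neither a product separator nor a virtual factor separator, and conjectured that only the latter matter. Camp and Mihalik \cite{CM} confirmed this for right-angled groups not containing $\mathbf Z^3$. Their conjecture is the right-angled case of Corollary~\ref{cor:LC}, see Remark~\ref{rem:VFS}. Hruska and Ruane \cite{HR} characterised local connectedness for CAT(0) groups with isolated flats. Connectivity of other boundaries of Coxeter groups is studied in \cite{CL,Mu}. For $n\geq 1$ we know of no earlier criterion allowing arbitrary flats, even for right-angled groups acting on their Davis complexes.

Higher local connectedness is the main hypothesis in Bestvina's characterisation of the universal Menger compacta $\mu^n$. This allows us to identify some boundaries completely.

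\begin{thm}\label{thm:Menger}
For every $n\geq1$ there is a right-angled Coxeter group all of whose CAT(0) boundaries are homeomorphic to $\mu^n$.
\end{thm}

Higher-dimensional Menger compacta were realised as boundaries by Dranishnikov \cite{Dr} and by Dymara and Osajda \cite{DO}, who obtained $\mu^3$ from a hyperbolic group. Our groups contain $\mathbf Z^{n+1}$, and the point of Theorem~\ref{thm:Menger} is that it covers all dimensions and all CAT(0) spaces.

The starting point of our proof is an idea of Caprace and Przytycki \cite[Theorem~4.1]{CP}. To study the complement of a tubular neighbourhood of a wall, they push paths away from the wall without crossing any wall orthogonal to it. The directions forbidden at a vertex form a set $I\cup T^\perp$, and pushing is possible when these sets do not separate. We do the same for complexes of dimension $n+1$, with an irreducible parabolic subgroup in place of the wall. Since orthogonal walls are not crossed, in a product region we can advance in one factor while the others wait. This lets us steer. Our main task is to steer along the geodesics of $X$ with a summable error, so that the pushed complex converges in $\partial X$. The general plan of pushing fillings to infinity goes back to Bestvina and Mess \cite{BM}, and the need to balance commuting directions appears, for two directions, in \cite{CM}.

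\medskip
Here is the plan of the article. Section~\ref{sec:Cox} contains the facts we need about walls and about actions on CAT(0) spaces. In Section~\ref{sec:push} we set up the pushing procedure. In Section~\ref{sec:char} we state the steering result, Theorem~\ref{thm:straight}, and deduce Theorem~\ref{thm:main} and its corollaries. We prove Theorem~\ref{thm:straight} in Section~\ref{sec:straight} and Theorem~\ref{thm:Menger} in Section~\ref{sec:Menger}. Appendix~\ref{App} collects three comparison estimates.

\section{Coxeter groups}\label{sec:Cox}

\subsection{Preliminaries}\label{sec:prelim}

Our general reference is \cite{Davis}. A subset $K\subset S$ is \textbf{spherical} if $W_K=\la K\ra$ is finite. It is \textbf{irreducible} if it is not the disjoint union of two non-empty commuting subsets, and its \textbf{components} are its maximal irreducible subsets. We write $K_\infty$ for the union of the non-spherical components of $K$, and $K^\perp$ for the set of elements of $S\setminus K$ that commute with $K$.

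Let $\A$ be the Davis complex with its CAT(0) metric. Its vertex set is $W$, and its cells are convex polytopes spanned by the cosets $yW_K$ with $K$ spherical. We write $|y,z|$ for the word distance and put $|y|=|1,y|$. A \textbf{geodesic} is a shortest edge-path, while CAT(0) geodesics are called \textbf{segments}. A \textbf{wall} is the fixed-point set of a reflection. It is a wall \textbf{of} a subgroup if that subgroup contains the reflection. Distinct walls are \textbf{orthogonal} if their reflections commute. Let $\Delta$ be the largest number of walls crossing a cell.

A \textbf{residue} of type $K$ and rank $|K|$ is a coset $R=yW_K$. Its stabiliser is a \textbf{parabolic} subgroup. The walls of $R$ are those of its stabiliser; they are exactly the walls separating two vertices of $R$. The \textbf{projection} $\pi_R(z)$ is the vertex of $R$ which is not separated from $z$ by any wall of $R$. The walls between $z$ and $\pi_R(z)$ are those separating $z$ from $R$.

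We write $y\leq z$ if every wall separating $1$ from $y$ also separates $1$ from $z$. The set $J(y)=\{s\in S\mid ys<y\}$ is spherical. Each cell has a least vertex, its \textbf{bottom}, and a greatest vertex, its \textbf{top}.

For $Y\subset W$, let $\A[Y]$ be the union of the cells with all vertices in $Y$. If $y\in Y$, then $\A[Y]$ is obtained from $\A[Y\setminus\{y\}]$ by coning off a copy of the link of $y$, because a polytope is the cone from $y$ over its faces not containing $y$. We use this as in Bestvina--Brady Morse theory \cite{BB}. For example, let $Y$ be non-empty and \textbf{convex}, \emph{i.e.} an intersection of half-spaces. If we add its vertices in order of distance from one of them, then all the links are simplices. Hence $\A[Y]$ is contractible.

We denote the simple roots by $\alpha_s$ and the invariant bilinear form by $\la\cdot,\cdot\ra$.

\begin{lemma}[{\cite[Propositions 4.2 and 5.5]{Deo}}]\label{lem:Deo}\
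\begin{enumerate}[(i)]
\item Let $T$ be irreducible and non-spherical, and let $s\in T$. Then $W_{T\setminus\{s\}}$ has infinite index in $W_T$, and infinitely many roots of $W_T$ involve $\alpha_s$.
\item If $K=K_\infty$, then the centraliser of $W_K$ is $W_{K^\perp}$, and the residues with stabiliser $W_K$ are the $uW_K$ with $u\in W_{K^\perp}$.
\end{enumerate}
\end{lemma}

A \textbf{column} is a subgroup $Q=vW_Tv^{-1}$ with $T$ irreducible and non-spherical. It is \textbf{Euclidean} if $T$ is affine and $|T|\geq3$. We denote its centraliser by $Q^\perp$, put $\Pi_Q=vW_{T\cup T^\perp}$, and let $\pi_Q$ be the projection to the residue $vW_T$. By Lemma~\ref{lem:Deo}(ii), neither $\Pi_Q$ nor the elements $\pi_Q(y)^{-1}\pi_Q(z)$ depend on the choice of $v$.

\subsection{Full geodesics}

A geodesic in a residue $R$ of type $K$ is \textbf{$m$-full} in $R$ if it is a concatenation of $m$ subpaths, called \textbf{blocks}, each of which uses every label in $K$. The reflections in the walls crossed by one block generate the stabiliser of $R$. If $m>\Delta$, then $K=K_\infty$.

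We \textbf{colour} the walls by their orbits under a torsion-free normal subgroup of finite index. Distinct walls of the same colour are disjoint, since the product of their reflections lies in that subgroup.

\begin{lemma}\label{lem:deep}
There is a constant $N_0$ with the following property. Let $\gamma$ be $m$-full in $R$, and let $H$ be a wall whose reflection neither belongs to nor centralises the stabiliser of $R$. Then $\gamma$ crosses at least $m-N_0$ walls disjoint from $H$.
\end{lemma}

\begin{proof}
Every block crosses a wall not orthogonal to $H$. So it suffices to bound the number of walls of one colour which are crossed by $\gamma$ and meet $H$ non-orthogonally.

We can assume $R=W_K$. The $W_K$-orbit of the positive root $\beta$ of $H$ consists of positive roots. After a translation by $W_K$, the root $\beta$ has minimal depth in this orbit. Then $f=\la\beta,\cdot\ra$ satisfies $f(\alpha_s)\leq0$ for $s\in K$, by \cite[Lemma~1.7]{BrH}. Thus the roots of $W_K$ with $f<0$ are positive, and those with $f>0$ are negative.

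Represent the walls being counted by the roots whose half-spaces contain the initial vertex of $\gamma$. On these roots $f$ takes non-zero values in a fixed finite set, because finite subgroups of $W$ have bounded order. We show that these values are distinct. Suppose $f(\beta_0)=f(\beta_1)$. The two half-spaces are nested, so $k=\la\beta_0,\beta_1\ra\geq1$. The relation $\beta_{j+1}+\beta_{j-1}=2k\beta_j$ defines distinct roots $\beta_j$ of $W_K$ for all $j\in\mathbf Z$, and by induction $f(\beta_j)/f(\beta_0)\geq1$. Hence all $\beta_j$ have the same sign. But the reflection in $\beta_0$ sends $\beta_j$ to $-\beta_{-j}$, so it changes the sign of infinitely many roots. This is impossible.
\end{proof}

A \textbf{chain} is a sequence of walls bounding strictly nested half-spaces. The \textbf{parabolic closure} of a set of walls is the smallest parabolic subgroup containing their reflections. We need the following form of the Grid Lemma of Caprace and Przytycki.

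\begin{thm}[{\cite[Lemma~2.8]{CMa}}]\label{thm:grid}
There is a constant $N_1$ with the following property. Consider two chains of at least $2N_1+2$ walls, such that every wall of the first meets every wall of the second. Delete the first $N_1$ and the last $N_1$ walls of each chain, and call what is left its \textbf{core}. Then the parabolic closures of the two cores are columns which either commute, or are equal and Euclidean.
\end{thm}

The next lemma says that a full geodesic in a non-Euclidean column is a bottleneck. Compare the descriptions of Morse geodesics in \cite{CL,CCT}.

\begin{lemma}\label{lem:neck}
There is a constant $M$ with the following property. Let $R$ be a residue of a non-Euclidean column, let $\alpha\mu\beta$ be a geodesic in $R$ such that $\mu$ is $M$-full, and let $y\in W$. Call a wall crossed by this geodesic positive if it does not separate $y$ from the initial vertex, and negative otherwise. Then $\alpha$ crosses fewer than $M$ positive walls, or $\beta$ crosses fewer than $M$ negative walls.
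\end{lemma}

\begin{proof}
Projecting $y$ to $R$, we can assume $R=W$. Suppose that the conclusion fails. A positive wall meets every negative wall crossed later, since $y$ and the geodesic occupy all four intersections of their half-spaces.

The \emph{class} of a wall is its colour together with its sign. Let $v$ be a vertex of $\mu$. For a positive class $\kappa$, consider the chain of walls of class $\kappa$ crossed before $v$. For a negative class, consider those crossed after $v$. Let $G_\kappa(v)$ be the parabolic closure of the core of this chain, or the trivial group if the chain has fewer than $2N_1+2$ walls. For large $M$, there are classes of both signs with $G_\kappa(v)\neq1$.

Each $G_\kappa(v)$ is monotone in $v$, so it changes at most $|S|$ times. Hence for large $M$ there is a long run of blocks on which all $G_\kappa=G_\kappa(v)$ are constant. Some block of this run crosses none of the first $N_1+1$ and none of the last $N_1+1$ walls of any class in the run. Each wall crossed by this block is a wall of some $G_\kappa$. Thus the $G_\kappa$ generate $W$.

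Apply Theorem~\ref{thm:grid} to classes of opposite signs. If two such groups are equal and Euclidean, then every $G_\kappa$ equals or centralises this group, which is therefore normal. Otherwise, the subgroup generated by the negative $G_\kappa$ centralises the positive ones. It is then normal, and it lies in the centraliser of a column. In both cases a proper parabolic subgroup contains a non-trivial normal subgroup of $W$. The smallest parabolic subgroup containing the latter is normal, which contradicts irreducibility.
\end{proof}

\subsection{Actions on CAT(0) spaces}

Fix an action as in Theorem~\ref{thm:main} and a basepoint $o\in X$. For $y,z\in W$ and a column $Q$ we put
$$d(y,z)=d(yo,zo),\qquad \|y\|=d(1,y),\qquad d_Q(y,z)=d(\pi_Q(y),\pi_Q(z)).$$
The orbit map is a quasi-isometry. Since $\A$ and $X$ are CAT(0), we can extend it to a continuous quasi-isometry $\phi\colon\A\to X$ and choose a continuous quasi-inverse $\psi$. The constants implied by $O(\cdot)$ depend only on these data, on $n$, and on the parameter $\rho$ where one is present.

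The following way of counting walls comes from \cite{MT}.

\begin{lemma}\label{lem:track}\
\begin{enumerate}[(i)]
\item If $yo$ is within $O(1)$ of the segment $[zo,z'o]$, then only $O(1)$ walls separate $y$ from $\{z,z'\}$.
\item If $y_jo$ and $y'_jo$ converge to the same point of $\partial X$, then the number of walls separating $1$ from $\{y_j,y_j'\}$ tends to infinity.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $p$ be a point of the segment near $yo$, and let $r$ be the reflection in such a wall. Approximate $[zo,p]$ and $[p,z'o]$ by edge-paths. Both paths cross the wall, so each of the two segments contains a point moved by $O(1)$ under $r$. The displacement function is convex, so $r$ moves $p$ by $O(1)$. This leaves $O(1)$ possibilities for $y^{-1}ry$.

(ii) Apply (i) to a vertex $v$ close to a distant point of the limiting ray. For large $j$, all but $O(1)$ of the $|v|$ walls separating $1$ from $v$ separate $1$ from $\{y_j,y'_j\}$.
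\end{proof}

\begin{cor}\label{cor:neck}
Let $Q$ be a non-Euclidean column, and let $v\leq v'\leq z$. Suppose that $\pi_Q(v)$ and $\pi_Q(v')$ are joined by an $M$-full geodesic, and that at most $\rho$ walls of $Q$ separate a vertex $q$ from $\{1,v\}$. Then
$$d_Q(q,z)\geq d_Q(q,v)+d_Q(v,z)-O(|v,v'|).$$
\end{cor}

\begin{proof}
Replace all the vertices by their projections, and put $v_0=\pi_Q(1)$. Take a geodesic $\alpha\mu\beta$ through $v_0,v,v',z$. For a vertex $y$, let $a(y)$ be the number of positive walls of $\alpha$, and $b(y)$ the number of negative walls of $\beta$. We have $b(q)\leq\rho$ and $a(z)=0$, and always $\min\{a,b\}<M$. Hence an edge-path approximating $[qo,zo]$ contains a vertex $y$ with $a(y),b(y)=O(1)$. A wall separating $y$ from $\{v_0,z\}$ separates either $y$ from $\{q,z\}$, or $q$ from $\{v_0,v\}$. There are $O(1)$ of those by Lemma~\ref{lem:track}(i). Therefore $|y,v|\leq|v,v'|+O(1)$.
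\end{proof}

\begin{lemma}\label{lem:split}
Let $K_1,\dots,K_m$ be the non-spherical components of $K\subset S$.
\begin{enumerate}[(i)]
\item The group $G=W_{K_1}\times\dots\times W_{K_m}\times W_{K_\infty^\perp}$ preserves a non-empty closed convex subset of $X$ which splits equivariantly as a product, with one factor for each factor of $G$.
\item If $w\in W_K$ has coordinates $w_i\in W_{K_i}$, then $\|w\|=(\sum\|w_i\|^2)^{1/2}+O(1)$.
\item Let $Q$ be a Euclidean column, acting as a reflection group on a Euclidean space $\E$. Let $e(y)$ be the barycentre of the alcove corresponding to $\pi_Q(y)$. After rescaling $\E$, we have $d_Q(y,z)=|e(y)-e(z)|+O(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Monod's splitting theorem \cite[Corollary~10]{Monod}, the conclusion of (i) holds for any product of groups acting on a proper CAT(0) space without a fixed point at infinity. Suppose that $G$ fixes $\xi\in\partial X$. Being generated by involutions, it preserves a Busemann function at $\xi$. Choose $g_j\in W$ with $g_jo$ tending to $\xi$ at bounded distance from a ray. For $s\in K_\infty$, the elements $g_j^{-1}sg_j$ range over a finite set, so after extraction they do not depend on $j$. Then $g_jg_1^{-1}\in G$ by Lemma~\ref{lem:Deo}(ii). So the Busemann function is constant on the points $g_jo$, which is absurd.

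This proves (i), and (ii) follows by moving the basepoint into the product. For (iii), the group $Q$ acts cocompactly on a flat of $X$ by \cite[II.7.2]{BH}. By Bieberbach's theorem and irreducibility, this is the standard action up to scale.
\end{proof}

\section{Pushing without crossing orthogonal walls}\label{sec:push}

In this section we fix $n\geq-1$ and assume $(C_n)$. Here $(-1)$-connected means non-empty, so $(C_{-1})$ always holds. A \textbf{polyhedron} is the underlying space of a locally finite simplicial complex \emph{of dimension at most $n+1$}. Open subsets of polyhedra are polyhedra. Maps from polyhedra to $\A$ are always continuous.

\subsection{Successors}

Let $P$ be a polyhedron and $g\colon P\to\A$ a map. We write $c_g(x)$ for the smallest cell containing $g(x)$, and $\ug(x)$ for its bottom. For all $x$ near a given point $v$, the cell $c_g(v)$ is a face of $c_g(x)$. In that case $\ug(x)\leq\ug(v)$, and these vertices are at distance at most $\Delta$.

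\begin{defin}
Let $\M$ be a set of walls and $c$ a cell. Let $\CC_\M(c)\subset W$ be the intersection of those half-spaces containing $c$ which either do not contain $1$, or are bounded by a wall of $\M$. A map $h\colon P\to\A$ is an \textbf{$\M$-successor} of $g$ if $h(x)\in\A[\CC_\M(c_g(x))]$ for all $x$. For empty $\M$ we simply say \textbf{successor}. The \textbf{step} at $x$ is the pair $(\ug(x),\uh(x))$, and its \textbf{length} is $|\ug(x),\uh(x)|$.
\end{defin}

Thus $\ug(x)\leq\uh(x)$, and the step crosses at most $\Delta$ walls of $\M$. If a cell $c'$ lies in $\A[\CC_\M(c)]$, then $\CC_\M(c')\subset\CC_\M(c)$. So the relation of being an $\M$-successor is transitive, and the bound $\Delta$ survives iteration. It also passes to subsets of $\M$.

We construct all our maps by the following standard device.

\begin{lemma}\label{lem:select}
Let $(U_v)$ be an open cover of a polyhedron $P$. To each non-empty finite set $\sigma$ of indices with $\bigcap_{v\in\sigma}U_v\neq\emptyset$ assign an $n$-connected subcomplex $A(\sigma)\subset\A$, increasing with $\sigma$. Then there is a map $h\colon P\to\A$ such that each $h(x)$ lies in some $A(\sigma)$ with $|\sigma|\leq n+2$ and $x\in\bigcap_{v\in\sigma}U_v$.
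\end{lemma}

\begin{proof}
Triangulate $P$ so that the star of each vertex lies in some $U_v$, and define $h$ by induction on the skeleta.
\end{proof}

The next lemma stops a sequence of successors at a distance depending on the point.

\begin{lemma}\label{lem:stop}
Let $g\colon P\to\A$ be a map, let $t\colon P\to[0,\infty)$ be continuous, and put $U=\{t>0\}$. Let $g_0=g|_U,g_1,g_2,\dots$ be maps $U\to\A$, each a successor of the previous one, with steps of length between $1/\e$ and $w$, where $\e\leq 1$. Then $g$ has a successor $h$ with the following properties.
\begin{enumerate}[(i)]
\item For $x\notin U$ we have $h(x)\in c_g(x)$.
\item If all $g_i$ are $\M$-successors of $g$ on a component of $U$, then so is $h$.
\item For $x\in U$ we have $|\ug(x),\uh(x)|=O(t(x)+w)$, and there is $j$ such that $\ug_j(x)\leq\uh(x)$, $|\ug_j(x),\uh(x)|=O(w)$ and
$$\sum_{i=1}^jd(\ug_{i-1}(x),\ug_i(x))=t(x)+O(\e t(x)+w).$$
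\end{enumerate}
\end{lemma}

\begin{proof}
On $U$ consider the continuous functions $\lambda_j=j+\sum_{i\leq j}d(\phi g_{i-1},\phi g_i)$, and let $j(x)$ be the largest $j$ with $\lambda_j(x)\leq t(x)$. The first $j(x)$ steps have total length $O(t(x))$. Hence $j(x)=O(\e t(x))$, which gives the displayed formula. Outside $U$ put $j(x)=0$ and $g_0=g$.

For $v\in P$ let $y_v=\ug_{j(v)}(v)$. Choose a neighbourhood $U_v$ on which $j(x)\in\{j(v)-1,j(v)\}$ and $c_{g_i}(v)\subset c_{g_i}(x)$ for $i\leq j(v)$. For $v\notin U$ this is possible because $t<1$ near $v$. For $v\in U$ we also require that $U_v$ lies in one component of $U$. Apply Lemma~\ref{lem:select} with $A(\sigma)$ spanned by the convex hull of $\{y_v\mid v\in\sigma\}$.

Let $x\in U_v$. Then $y_v\geq\ug_{j(x)}(x)$, and these two vertices are at distance $O(w)$. Moreover $y_v$ lies in $c_g(x)$ in case (i), and in $\CC_\M(c_g(x))$ in case (ii). All these conditions pass to the convex hull of $n+2$ vertices. For the distance bound, note that a wall cutting the hull separates two of those vertices.
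\end{proof}

\subsection{Channels}

For a set of walls $\M$ and $y\in W$, let $\M(y)$ be the set of $s\in S$ such that the wall between $y$ and $ys$ belongs to $\M$.

\begin{defin}\label{def:channel}
Let $\UU\subset W$ be upward closed for $\leq$. The pair $(\UU,\M)$ is a \textbf{channel} if every $y\in\UU$ satisfies the following.
\begin{enumerate}[a)]
\item If $J(y)\subset F\subset J(y)\cup\M(y)$, then $L-F$ is $n$-connected.
\item If $yW_\sigma$ is a cell with bottom $y$, then every wall of $\M$ crossing it also crosses its face $yW_{\sigma\cap\M(y)}$.
\end{enumerate}
\end{defin}

Here is the higher-dimensional version of the path pushing in \cite{CP}.

\begin{prop}\label{prop:push}
Let $(\UU,\M)$ be a channel and let $g\colon P\to\A$ satisfy $\ug(P)\subset\UU$. For each integer $t\geq0$, there is an $\M$-successor of $g$ with steps of length between $t$ and $t+2\Delta$.
\end{prop}

\begin{proof}
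Let $c$ be a cell with bottom $y_0\in\UU$, and put $\CC=\CC_\M(c)\subset\UU$. Write $A_c[a,b]$ for the subcomplex spanned by the $y\in\CC$ with $a\leq|y|\leq b$. We claim that it is $n$-connected for $a\geq|y_0|$ and $b\geq a+\Delta$.

Given $y\in\CC$, let $F$ consist of $J(y)$ and of those $s\in\M(y)$ whose wall at $y$ does not cross $c$. Let $\sigma$ be a simplex of $L-F$. The stabiliser of $yW_{\sigma\cap\M(y)}$ is generated by reflections preserving $c$. So by b), every wall of $\M$ crossing $yW_\sigma$ crosses $c$, whence $yW_\sigma\subset\CC$. It follows that the cells of $\A[\CC]$ with bottom $y$ form the link $L-F$, which is $n$-connected by a). Starting from the contractible complex $\A[\CC]$, delete the vertices in order of increasing $|y|$. This shows that $A_c[a,\infty]$ is $n$-connected.

Next let $y\in\CC$ with $|y|>b$. The cells of $\A[\CC]$ with top $y$ are faces of a single cell of positive dimension, and this cell lies in $A_c[a,\infty]$. So the inclusion of $A_c[a,b]$ in $A_c[a,\infty]$ is a homotopy equivalence. This proves the claim.

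Now let $U_v=\{x\mid c_g(v)\subset c_g(x)\}$. For $\sigma$ as in Lemma~\ref{lem:select}, let $c$ be the smallest cell containing the $c_g(v)$ with $v\in\sigma$. Let $y_0,y_1$ be its bottom and top. Apply that lemma with $A(\sigma)=A_c[|y_0|+t,|y_1|+t+\Delta]$.
\end{proof}

Let $Q$ be a column. Let $\M_Q$ be the set of walls of $Q^\perp$, and let $\UU_Q$ be the set of vertices $y$ such that
\begin{itemize}
\item some wall of $Q$ separates $1$ from $y$, and
\item every wall separating $1$ from $\Pi_Q$ separates $1$ from $y$, and is itself separated from $y$ by another wall.
\end{itemize}
This set is upward closed, and its elements satisfy $y\geq\pi_{\Pi_Q}(1)$. In particular,
\begin{equation}\label{eq:exit}
\text{if } y\in\UU_Q \text{ and } y\leq y'\in\Pi_Q, \text{ then } y\in\Pi_Q.
\end{equation}

Suppose that $Q$ is Euclidean. Let $\Omega$ be the finite set of unit vectors spanning the extreme rays of the Weyl chambers of its linear part. For $\omega\in\Omega$, let $\M_\omega$ consist of $\M_Q$ and of the walls of $Q$ parallel to $\omega$ in $\E$. The other walls of $Q$ are \textbf{transverse}, and $\omega$ points to their \textbf{forward} side. Let $\UU_\omega$ be the set of $y\in\UU_Q$ such that each parallel class of transverse walls has a member separating $1$ from $y$, with $y$ on its forward side. This set is also upward closed. If $y\in\UU_\omega$, then $y$ lies on the forward side of \emph{every} transverse wall separating it from $1$.

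\begin{prop}\label{prop:channel}
The pairs $(\UU_Q,\M_Q)$ and $(\UU_\omega,\M_\omega)$ are channels.
\end{prop}

\begin{proof}
Let $(\UU,\M)$ be one of these pairs and let $y\in\UU$. Put $z=\pi_{\Pi_Q}(1)\leq y$, and let $T$ be the type of $Q$.

b) In the basis $(z\alpha_s)_{s\in S}$, the roots $y\alpha_s$ with $s\in\sigma$ are positive. A wall crossing $yW_\sigma$ has a root $\sum_{s\in\sigma}\lambda_sy\alpha_s$ with $\lambda_s\geq0$. If this is a root of $Q^\perp$, or of $Q$, then so is every $y\alpha_s$ with $\lambda_s>0$. This settles the case of $\M_Q$. In the Euclidean case, view the roots of $Q$ as affine functions on $\E$. Those among the $y\alpha_s$ have slopes of the same weak sign along $\omega$, since $ys\in\UU_\omega$. So if a positive combination has slope zero, then so has each of its terms.

a) Let $V$ and $V'$ be the sets of $s\in S$ whose wall at $y$ is a wall of $Q$ and of $Q^\perp$, respectively. These two sets commute. Put $J'=J(y)\setminus(V\cup V')$, so that $F\subset J'\cup V\cup V'$.

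The wall at $y$ of any $s\in J'$ is adjacent to $y$, so it does not separate $1$ from $\Pi_Q$. Hence it separates $z$ from $y$. Put $u=z^{-1}y$, and let $f$ be the linear form summing the coefficients of the $\alpha_s$ with $s\notin T\cup T^\perp$. Then $f(u\alpha_s)<0$ for $s\in J'$, while $f(u\alpha_s)=0$ for $s\in V\cup V'$. Thus $u$ makes negative every positive root of $W_{J'\cup V\cup V'}$ which involves an element of $J'$. There can be only finitely many such roots. By Lemma~\ref{lem:Deo}(i), the components of $J'\cup V\cup V'$ meeting $J'$ are spherical. So $F_\infty\subset V\cup V'$.

The set $F\cap V$ is spherical. For $\M_Q$ this holds because it lies in $J(y)$. For $\M_\omega$, its walls bound the alcove $\pi_Q(y)$. This alcove has a facet through which $\omega$ points outwards. The wall of that facet is transverse and does not separate $1$ from $y$. So $F\cap V$ corresponds to a proper subset of the facets, and it is spherical.

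Consequently $F_\infty\subset V'$, and $Q$ centralises $yW_{F_\infty}y^{-1}$. By Lemma~\ref{lem:Deo}(ii) we have $Q\subset yW_{T'}y^{-1}$ for a component $T'$ of $F_\infty^\perp$, which is necessarily non-spherical. Some wall of $Q$ separates $1$ from $y$, so $y$ is not the projection of $1$ to $yW_{T'}$. Hence $J(y)$ meets $T'$. Thus $I=F\cap T'$ is non-empty and spherical, and $F\setminus I\subset T'^\perp$. Now $(C_n)$ applies.
\end{proof}

\section{Characterisation of locally $n$-connected boundaries}\label{sec:char}

In this section we state the steering theorem and derive Theorem~\ref{thm:main} from it.

\subsection{Pushing to infinity}

Let $Q$ be a column and $g\colon P\to\A$ a map. A function on $P$ has \textbf{oscillation} at most $\rho$ if each point has a neighbourhood whose image has diameter at most $\rho$. A \textbf{$\rho$-viewpoint} for $g$ and $Q$ is a function $q\colon P\to W$ of oscillation at most $\rho$, such that at most $\rho$ walls of $Q$ separate $q(x)$ from $\{1,\ug(x)\}$. It is then also a $\rho$-viewpoint for every successor of $g$.

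The \textbf{loss} of a step $(z,z')$ at $x$ is
$$d(z,z')-\big(d_Q(q(x),z')-d_Q(q(x),z)\big).$$
The step is \textbf{$\e$-straight} if its loss is at most $\e|z,z'|$. Under concatenation of steps, length is additive and loss is subadditive. The loss is always $O(|z,z'|)$.

\begin{thm}\label{thm:straight}
Assume $(C_n)$, where $n\geq-1$. For each $\rho$ there are $p\geq1$ and $\e_0>0$ such that the following holds for $0<\e\leq\e_0$. Let $Q$ be a column, let $g\colon P\to\A$ satisfy $\ug(P)\subset\UU_Q$, and let $q$ be a $\rho$-viewpoint. Then $g$ has an $\M_Q$-successor such that all steps have length between $\e^{-1}$ and $\e^{-p}$, and all steps ending in $\Pi_Q$ are $\e$-straight.
\end{thm}

We postpone the proof to Section~\ref{sec:straight}. The theorem can be iterated on the set $\{t>0\}$, and the result stopped by Lemma~\ref{lem:stop}, with $w=\e^{-p}$. We call this \textbf{advancing by $t$ in $Q$ with accuracy $\e$}. If the resulting step $(z,z')$ at $x$ ends in $\Pi_Q$, then \eqref{eq:exit} and Lemma~\ref{lem:stop}(iii) give, with $t=t(x)$ and $q=q(x)$,
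\begin{equation}\label{eq:advance}
\begin{split}
d(z,z')&\leq t+O(\e t+w),\\
d_Q(q,z')-d_Q(q,z)&\geq t-O(\e t+w).
\end{split}
\end{equation}

It is essential that the lengths in Theorem~\ref{thm:straight} are polynomial in $1/\e$, since this makes the errors below summable. Let $\bar d$ be the metric on $X\cup\partial X$ defined in Appendix~\ref{App}.

\begin{prop}\label{prop:limit}
Let $W$ be irreducible and infinite, and assume $(C_n)$, where $n\geq-1$. There are $r_0,\delta>0$ such that every $g\colon P\to\A$ with $\|\ug\|\geq r_0$ has successors $g_j$ for which $\phi g_j$ converges uniformly to a continuous map $g_\infty\colon P\to\partial X$ satisfying
$$\bar d(\phi g(x),g_\infty(x))=O(\|\ug(x)\|^{-\delta}).$$
\end{prop}

\begin{proof}
We use $Q=W$ and $q=1$. Then $\Pi_Q=W$ and $\UU_Q=W\setminus\{1\}$. Take $r_0=2^{j_0}$ with $j_0$ large, and put $g_{j_0}=g$.

Suppose $\|\ug_j\|\geq2^j$. Choose a continuous function $t$ with values in $[0,2^{j+2}]$, equal to $2^{j+2}$ where $d(o,\phi g_j)\leq2^{j+2}$, and to $0$ where $d(o,\phi g_j)\geq2^{j+3}$. Obtain $g_{j+1}$ by advancing by $t$ with accuracy $\e_j=2^{-j/(2p)}$. Then $w=2^{j/2}$, so the errors in \eqref{eq:advance} are $O(2^j\e_j)$. In particular $\|\ug_{j+1}\|\geq2^{j+1}$. By Lemma~\ref{lem:cat}(ii,iii),
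$$\bar d(\phi g_j,\phi g_{j+1})=O(\e_j^{1/2})=O(2^{-\delta j}),\qquad\text{where }\delta=1/(4p).$$
This gives uniform convergence. As long as $2^{j+4}\leq\|\ug(x)\|$, the point $g_{j+1}(x)$ stays in the cell $c_g(x)$. Summing over the remaining $j$ gives the estimate.
\end{proof}

\subsection{The characterisation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:split}(i) with $K=S$, the space $\partial X$ is a join of CAT(0) boundaries of the infinite irreducible factors of $W$. A join $Y*Y'$ of non-empty compacta is locally $n$-connected if and only if $Y$ and $Y'$ are. Indeed, it is covered by two open sets, each a product of one factor with the open cone over the other. Likewise, $(C_n)$ holds for $S$ if and only if it holds for each component, since $L$ is the join of their nerves and $D$ may contain all the other components. So we can assume that $W$ is irreducible and infinite.

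\smallskip\noindent\textbf{Condition $(C_n)$ is sufficient.}
Fix $\xi\in\partial X$ and a large $r$. Let $\alpha$ map the $k$-sphere, where $k\leq n$, to the neighbourhood of $\xi$ formed by the rays from $o$ whose point at distance $r$ is within $1$ of that of $[o,\xi)$. Extend $\alpha$ to the disc by following these rays down to distance $r$, and then filling inside the unit ball. Composing with $\psi$ gives a map $g$ from the open disc to $\A$, with $\|\ug\|\geq r-O(1)$. The map $\phi g$ extends continuously by $\alpha$, and its image is within $\bar d$-distance $O(1/r)$ of $\xi$. By Proposition~\ref{prop:limit}, the map $g_\infty$ also extends continuously by $\alpha$. So $\alpha$ bounds a disc in $\partial X$ within $O(r^{-\delta})$ of $\xi$.

\smallskip\noindent\textbf{Condition $(C_n)$ is necessary.}
Let $\partial X$ be locally $n$-connected. By induction we have $(C_{n-1})$, so Proposition~\ref{prop:limit} applies to spheres of dimension $k\leq n$. Let $T,I,D$ be as in $(C_n)$, put $F=I\cup D$, and let $\alpha$ map the $k$-sphere to $L-F$. We show that $\alpha$ is null-homotopic.

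By Lemma~\ref{lem:Deo}(i), there are infinitely many $y\in W_T$ with $J(y)\subset I$, namely the shortest elements of the cosets of $W_{T\setminus I}$. Let $\xi\in\partial X$ be an accumulation point of the corresponding points $yo$. Each residue $yW_F=W_DyW_I$ is at finite Hausdorff distance from $W_D$. So all of them have the same limit set $\Lambda\subset\partial X$. Since $W_T$ and $W_D$ have no common wall, Lemma~\ref{lem:track}(ii) gives $\xi\notin\Lambda$.

Fix one such $y$ and put $R=yW_F$. For $s\in S$, let $A_s\subset\A$ be the open half-space containing $ys$ but not $y$. The complement of $\bigcup_{s\in F}A_s$ is a strict fundamental domain for the stabiliser of $R$. Let $\kappa$ be the folding of $\A$ onto it. Let $Z$ be the set of $a\in\A$ such that $\kappa(a)$ lies in no $A_s$. This is the union of the chambers around the vertices of $R$, and it misses $A_s$ for $s\notin F$. For $a\notin Z$, the set of $s$ with $\kappa(a)\in A_s$ is a simplex of $L-F$. We can thus define a continuous map
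$$\theta\colon\A\setminus Z\to L-F$$
whose barycentric coordinates are proportional to the distances from $\kappa(a)$ to the sets $\A\setminus A_s$.

Radial projection from $y$ gives a map $\iota\colon L-F\to\A$, sending each simplex $\sigma$ into the faces of the cell $yW_\sigma$ which do not contain $y$. Each of these faces lies in some $A_s$ with $s\in\sigma$. We have $\theta\iota(\sigma)\subset\sigma$, so $\theta\iota$ is homotopic to the identity. It therefore suffices to contract $g=\iota\alpha$ in $\A\setminus Z$.

Apply Proposition~\ref{prop:limit} to $g$. For $s\notin F$, the half-space $A_s$ does not contain $1$, because $J(y)\subset F$. So if it contains $c_g(x)$, then it contains all $g_j(x)$. Hence the homotopy along segments from $g$ to $g_j$ avoids $Z$.

If $yo$ is close enough to $\xi$, then $g_\infty$ is so close to $\xi$ that it bounds a disc in $\partial X\setminus\Lambda$. This disc is at positive $\bar d$-distance from any fixed tubular neighbourhood of $Ro$. Project the disc to the sphere of large radius $r$ about $o$. For large $j$, the projection of $\phi g_j$ to this sphere is within $1$ of the projection of $g_\infty$. So $\phi g_j$ is null-homotopic in $X$ outside the given tubular neighbourhood. Taking that neighbourhood large and applying $\psi$, we see that $g_j$ is null-homotopic in $\A\setminus Z$. Hence so is $g$.
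\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:ANR} and~\ref{cor:LC}]
The compactum $\partial X$ is finite-dimensional \cite{Sw}. So it is an absolute neighbourhood retract if and only if it is locally $n$-connected for all $n$. The subcomplex spanned by $I\cup D$ is a cone. In a PL sphere its regular neighbourhood is a ball, so its complement is contractible. This complement deformation retracts to $L-(I\cup D)$.

For compacta, local $0$-connectedness is the same as local connectedness. Every vertex of $T^\perp$ is adjacent in $L$ to the non-empty set $T\setminus I$, so $(C_0)$ need only be checked for $D=T^\perp$. By \cite[Theorem~1.2(b)]{CP}, a bipolar Coxeter group has a Coxeter generating set in which no $I\cup T^\perp$ separates, even when $T$ is allowed to be spherical.
\end{proof}

\begin{rem}\label{rem:VFS}
In our notation, a virtual factor separator is a separating set $F$ with $F_\infty^\perp$ non-spherical. A separating set $I\cup T^\perp$ is of this kind. Conversely, let $S$ be irreducible with $|S|\geq3$, let $F$ be such a separator, and let $T$ be a non-spherical component of $F_\infty^\perp$. Then $I\cup T^\perp$ separates, where $I=F\cap T$. If $I$ is empty, then $L-T^\perp$ is disconnected and has at least three vertices. So of any two elements of $T$, one can be removed leaving it disconnected.
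\end{rem}

\section{Straight successors}\label{sec:straight}

In this section we prove Theorem~\ref{thm:straight}, by induction on the rank of $Q$. It is enough to produce $O(\e)$-straight steps whose lengths are at least $1/\e$ and are bounded by a polynomial in $1/\e$. We omit integer parts. All successors below are $\M_Q$-successors. Thus any concatenation $(z,z')$ of steps ending in $\Pi_Q$ satisfies
$$d(z,z')=d_Q(z,z')+O(1).$$
Recall also that a function to a Euclidean space with oscillation $O(1)$ is within $O(1)$ of a continuous one, by a partition of unity.

\subsection{Euclidean columns}

Let $Q$ be Euclidean, with $\E$ and $e$ as in Lemma~\ref{lem:split}(iii). First make a step of length $1/\e+O(1)$, using Propositions~\ref{prop:push} and~\ref{prop:channel}. Let $z=z(x)$ be its endpoint. Choose a continuous vector $a=a(x)$ within $O(1)$ of $e(z)-e(q)$. If $z\in\Pi_Q$, then all but $O(1)$ of the walls just crossed are walls of $Q$ separating $q$ from $z$. In that case $1/|a|=O(\e)$.

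Write $a=\sum_{\omega\in\Omega}a_\omega\omega$ with $a_\omega\geq0$, using only the extreme rays of a closed Weyl chamber containing $a$. The coefficients $a_\omega$ are continuous. If $a_\omega$ exceeds a suitable constant $C$, then each transverse class has more than $\rho$ walls separating $q$ from $z$, with $z$ on the forward side. One of them separates $1$ from $z$. Hence $z\in\UU_\omega$. Put
$$t_\omega=\e^{-2}\,\frac{\max\{a_\omega-C,0\}}{\max\{|a|,1\}}.$$

For each $\omega$ in turn, iterate Proposition~\ref{prop:push} for $(\UU_\omega,\M_\omega)$ on $\{t_\omega>0\}$, with steps of length $1/\e+O(1)$. Stop at $t_\omega$ using Lemma~\ref{lem:stop}. Let $z'$ be the final vertex. The total length is $O(\e^{-2})$.

Suppose $z'\in\Pi_Q$. A step $(y,y')$ in the channel of $\omega$ crosses $O(1)$ walls parallel to $\omega$, and crosses transverse walls only forwards. So $e(y')-e(y)=d(y,y')\,\omega+O(1)$. Summing, we get
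$$e(z')-e(z)=\sum_\omega t_\omega\omega+O(1/\e)=\e^{-2}a/|a|+O(1/\e).$$
Thus the total loss is $O(1/\e)$, while the total length is comparable to $\e^{-2}$. This proves the theorem for $Q$.

\subsection{Non-Euclidean columns}

Now let $Q$ be non-Euclidean, of type $T$, and write $\pi=\pi_Q$. The \textbf{rank} of a step $(z,z')$ is the rank of the smallest residue containing $\pi(z)$ and $\pi(z')$. Let $(H_k)$ be the statement of Theorem~\ref{thm:straight} for the columns of type $T$, weakened as follows: \emph{every step ending in $\Pi_Q$ is $\e$-straight or has rank at least $k$}.

\begin{prop}\label{prop:induct}
If $1\leq k<|T|$, then $(H_k)$ implies $(H_{k+1})$.
\end{prop}

We first explain why this completes the proof of the theorem. Statement $(H_1)$ follows from Proposition~\ref{prop:push}, since a step in $\Pi_Q$ of length greater than $\Delta$ crosses a wall of $Q$. So $(H_{|T|})$ holds. Let $E=\e^{-p}$ be the bound on length that it gives. Apply it $ME^2$ times, and group the steps into windows of $ME$ consecutive steps.

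Consider a point whose final vertex $z'$ lies in $\Pi_Q$. A window has length at least $ME/\e$. So if fewer than $M$ of its steps fail to be $\e$-straight, then it is $O(\e)$-straight. If all windows are of this kind, we are done. Otherwise, let $v$ be the start of the first exceptional window. That window has length at most $ME^2$, and it projects to an $M$-full geodesic. By Corollary~\ref{cor:neck}, the loss of $(v,z')$ is $O(E^2)$. The total length is at least $E^2/\e$, so the whole step is $O(\e)$-straight, as required.

\begin{proof}[Proof of Proposition~\ref{prop:induct}]
We first iterate $(H_k)$. A point which loses much without gaining rank ends up deep inside a product of smaller columns. We then advance in each of these columns, in the proportions dictated by the segment coming from $q$.

Let $E=\e^{-p}$ be given by $(H_k)$. Let $p'$ be given by Theorem~\ref{thm:straight} for columns of smaller rank and for the constant $\rho'=O(1)$ found in Step~2. We set
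$$\tau=E^2/\e,\qquad\e'=\e/\tau,\qquad w=(\e')^{-p'},\qquad\ell=w/\e,\qquad m=C\ell,$$
where the large constant $C$ is also fixed in Step~2. All of $\tau,w,\ell,m$ are polynomial in $1/\e$, and
\begin{equation}\label{eq:scales}
\tau\leq w=\e\ell=\e'\tau\ell.
\end{equation}

\smallskip\noindent\textbf{Step 1: the points needing correction.}
Apply $(H_k)$ successively $mE$ times. Let $z_0(x)$ and $z(x)$ be the initial and the final vertex, so that
$$mE/\e\leq|z_0,z|\leq mE^2.$$
Let $B$ be the set of $x$ such that $z\in\Pi_Q$, the rank of $(z_0,z)$ is at most $k$, and at least $m$ of the steps are not $\e$-straight. For $x\in B$, the vertices $\pi(z_0)$ and $\pi(z)$ are joined by a geodesic which is $m$-full in a residue $vW_K$ of rank $k$. In particular $K=K_\infty$. Let $\Gamma(x)$ be the stabiliser of this residue.

Call $x^*\in B$ a \emph{witness} for $x$ if $z_0(x^*)$ and $z(x^*)$ are within $2\Delta$ of $z_0(x)$ and $z(x)$, respectively. Let $U$ be the interior of the set of points having a witness. It contains the closure of $B$. Choose a continuous $\chi\colon P\to[0,1]$ equal to $1$ on $B$ and to $0$ outside $U$.

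Moving the endpoints of a geodesic by $O(1)$ changes only $O(1)$ of the walls it crosses. Since $m$ is large, some block is unaffected. Hence for $x^*\in B$ we have the following.
\begin{equation}\label{eq:robust}
\parbox{0.85\textwidth}{If $y_0,y$ are within $O(1)$ of $z_0(x^*),z(x^*)$, then the reflections in the walls of $Q$ between $y_0$ and $y$ generate a group containing $\Gamma(x^*)$.}
\end{equation}
It follows that $\Gamma(x)=\Gamma(x^*)$ does not depend on the witness and is locally constant on $U$.

Put $R=vW_{K\cup(K^\perp\cap T)}$. By Lemma~\ref{lem:Deo}(ii), this residue depends only on $\Gamma$, and it contains every residue of $\Gamma$ in the image of $\pi$. Let $G_1,G_2,\dots$ be the infinite irreducible factors of its stabiliser, numbered once for each component of $U$. Since $T$ is irreducible and $K\neq T$, they are columns of smaller rank than $Q$. The residue $\Pi=\Pi_Q\cap\pi^{-1}(R)$ lies in each $\Pi_{G_i}$. The group $G_i^\perp$ contains $Q^\perp$ and the other $G_j$. We abbreviate $d_i=d_{G_i}$.

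\smallskip\noindent\textbf{Step 2: the direction of arrival.}
Let $x\in U$ have witness $x^*$, and put $z^*=z(x^*)\in\Pi$. Let $H$ be a wall of $Q$, but not of $R$, separating $1$ from $z^*$. Then $H$ already separates $1$ from $z_0(x^*)$, and its reflection neither belongs to nor centralises $\Gamma$. By Lemma~\ref{lem:deep},
\begin{equation}\label{eq:deep}
\text{at least } m-N_0 \text{ walls of } Q \text{ separate } H \text{ from } z^*.
\end{equation}

At least $m-O(1)$ walls of $Q$ separate $q$ from $z$, so $d_Q(q,z)\geq\ell$ if $C$ is large. Let $q'(x)$ be a vertex within $O(1)$ of the point of $[\pi(q)o,\pi(z)o]$ at distance $\ell$ from $\pi(z)o$.

We claim that $q'$ is within $O(1)$ of $R$. Consider a wall separating $q'$ from $R$, and hence from $\pi(z^*)$. With $O(1)$ exceptions it separates $q'$ from $\pi(z)$. With $O(1)$ further exceptions, by Lemma~\ref{lem:track}(i), it separates $\pi(q)$ from $\pi(z)$, and so it is a wall of $Q$. With at most $\rho$ further exceptions it separates $1$ from $z^*$. But then \eqref{eq:deep} gives $|q',\pi(z^*)|\geq m-N_0$, while this distance is $O(\ell)$. We fix $C$ so large that this is impossible, and the claim follows.

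We can therefore take $q'\in R$. By convexity of the metric of $X$, the function $q'$ has oscillation $O(1)$. A wall of $Q$ separating $q'$ from $\{1,z\}$ separates either $q'$ from $\{\pi(q),\pi(z)\}$, or $q$ from $\{1,z\}$. So on each component of $U$, the function $q'$ is a $\rho'$-viewpoint for the current map and every $G_i$. Here $\rho'=O(1)$ does not depend on $\e$, $\ell$ or $C$.

Choose continuous functions $\ell_i\geq0$ on $U$, within $O(1)$ of $d_i(q',z)$, which vanish unless more than $\rho'$ walls of $G_i$ separate $q'$ from $z$. By Lemma~\ref{lem:split}(ii),
\begin{equation}\label{eq:speeds}
\Big(\sum\ell_i^2\Big)^{1/2}=\ell+O(1).
\end{equation}

We check that $z\in\UU_{G_i}$ wherever $\ell_i>0$. The first condition holds by the choice of $\ell_i$. For the second, let $H$ separate $1$ from $\Pi_{G_i}$, and hence from $\Pi$. If $H$ is not a wall of $\Pi_Q$, then it separates $1$ from $\Pi_Q$, and we use $z\in\UU_Q$. Otherwise $H$ is a wall of $Q$ but not of $R$, and we use \eqref{eq:deep} together with $|z,z^*|\leq2\Delta$.

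\smallskip\noindent\textbf{Step 3: the correction.}
Put $t_i=\chi\tau\ell_i$, extended by zero outside $U$ and where there is no $G_i$. These functions are continuous. For $i=1,\dots,|S|$ in turn, advance by $t_i$ in $G_i$, with accuracy $\e'$ and viewpoint $q'$. Here the inductive hypothesis is applied on each component of $\{t_i>0\}$ separately, and Lemma~\ref{lem:stop} on all of $P$. Let $z'(x)$ be the final vertex. We obtain an $\M_Q$-successor of $g$, with steps of length at least $1/\e$ and at most $mE^2+O(\tau\ell)$.

Suppose that $z'\in\Pi_Q$ and that $(z_0,z')$ has rank at most $k$. We must show that $(z_0,z')$ is $O(\e)$-straight. If $x\notin B$, then fewer than $m$ of the steps in Step~1 fail to be $\e$-straight, so $(z_0,z)$ is $O(\e)$-straight. If $x\notin U$, then in addition $|z,z'|\leq\Delta$, and we are done.

Let $x\in U$. By \eqref{eq:robust} and the bound on the rank, the smallest residue containing $\pi(z_0)$ and $\pi(z')$ has stabiliser $\Gamma$. So $z$ and $z'$ lie in $\Pi$, and \eqref{eq:advance} applies to each advance. By \eqref{eq:scales} the errors are $O(\e\ell)$. Advancing in $G_j$ crosses only $O(1)$ walls of $G_i$ for $i\neq j$. Writing $u=\chi(x)\tau$, we obtain
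$$d_i(z,z')\leq u\ell_i+O(\e\ell),\qquad d_i(q',z')\geq(1+u)\ell_i-O(\e\ell).$$
By Lemma~\ref{lem:split}(ii), \eqref{eq:scales} and \eqref{eq:speeds}, this gives
$$d_Q(z,z')\leq u\ell+O(\e\ell),\qquad d_Q(q',z')\geq(1+u)\ell-O(\e\ell).$$
The triangle inequality now shows $d_Q(z,z')=u\ell+O(\e\ell)$. By Lemma~\ref{lem:cat}(i), the loss of $(z,z')$ with respect to the original viewpoint $q$ is
$$O(\e\ell+\e|z,z'|)=O(\e|z_0,z'|).$$
This finishes the case $x\notin B$. If $x\in B$, then $u=\tau$. The loss of $(z_0,z)$ is then $O(mE^2)=O(\e\tau\ell)=O(\e|z,z'|)$, and again $(z_0,z')$ is $O(\e)$-straight.
\end{proof}

\begin{rem}\label{rem:frozen}
Let $W$ be right-angled, so that every wall has a label in $S$. Let $S_0\subset S$, and let $\M_0$ be the set of walls with labels in $S_0$. Suppose that $L-(I\cup D\cup D')$ is $n$-connected for all $I,D$ as in $(C_n)$ and all $D'\subset S_0$. Then $(\UU_Q,\M_Q\cup\M_0)$ is a channel. Indeed, a) follows from the proof of Proposition~\ref{prop:channel}, and b) holds because the cells are cubes. There are no Euclidean columns, and all our successors were obtained from Proposition~\ref{prop:push} and Lemma~\ref{lem:stop}. Using these channels throughout, we can therefore take the maps $g_j$ of Proposition~\ref{prop:limit} to be $\M_0$-successors of $g$.
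\end{rem}

\section{Menger compacta}\label{sec:Menger}

By Bestvina's theorem \cite{Be}, a compact metric space is homeomorphic to $\mu^n$ if it is $n$-dimensional, $(n-1)$-connected and locally $(n-1)$-connected, and any two maps of the $n$-disc into it can be approximated by maps with disjoint images. We verify these conditions for a random nerve. The next lemma adapts an argument of Kahle \cite{Ka}.

\begin{lemma}\label{lem:partite}
Let the vertices of a finite flag complex be partitioned into sets $V_0,\dots,V_n$, none of which contains an edge. Suppose that for each $j$, every set of at most $(n+1)^2$ vertices outside $V_j$ has a common neighbour in $V_j$. Then the complex is $(n-1)$-connected.
\end{lemma}

\begin{proof}
For $n=0$ the complex is non-empty. For $n\geq1$ it is covered by the stars of the vertices in $V_n$. For $2\leq t\leq n+1$, the intersection of $t$ such stars satisfies the hypothesis for $n-1$, so by induction it is $(n-2)$-connected. Thus the nerve of the cover has a complete $n$-skeleton. The lemma follows from the nerve theorem \cite[Theorem~6]{Bj}.
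\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Menger}]
Let $S=V_0\sqcup\dots\sqcup V_n=S_1\sqcup S_2$, where each $V_j\cap S_i$ has $N$ elements. Join each pair of vertices from different sets $V_j$ independently with probability $1/2$. For large $N$ the following holds with positive probability.
\begin{enumerate}
\item[$(*)$] For all $i,j$, every set $A$ of at most $(n+1)^2$ vertices outside $V_j$ and every vertex $a\notin A$, some vertex of $V_j\cap S_i$ is adjacent to all of $A$, and is neither equal nor adjacent to $a$.
\end{enumerate}
Indeed, there are polynomially many conditions, and each fails with probability exponentially small in $N$. Fix such a graph. Let $W$ be the corresponding right-angled Coxeter group, acting geometrically on $X$. It is irreducible by $(*)$.

The nerve $L$ has dimension $n$, and by $(*)$ it contains an octahedral $n$-sphere. So $W$ contains $\mathbf Z^{n+1}$ and has virtual cohomological dimension $n+1$. Hence $\dim\partial X=n$ by \cite{GO}.

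Let $I,D$ be as in $(C_{n-1})$, and let $D'$ lie in $S_1$ or in $S_2$. The set $I\cup D$ lies in the star of any $a\in I$. By $(*)$ and Lemma~\ref{lem:partite}, the complex $L-(I\cup D\cup D')$ is $(n-1)$-connected, and so is $L$. In particular $\partial X$ is locally $(n-1)$-connected by Theorem~\ref{thm:main}.

As in the proof of Proposition~\ref{prop:push}, the subcomplex of $\A$ spanned by the vertices with $|y|\geq r$ is $(n-1)$-connected for every $r$. So a sphere of dimension less than $n$ in $\partial X$ can be pushed inwards along rays and filled far from the basepoint. Applying Proposition~\ref{prop:limit} to the resulting open disc, we see that the sphere bounds in $\partial X$. Thus $\partial X$ is $(n-1)$-connected.

Finally, let $\alpha^1,\alpha^2$ map the $n$-disc to $\partial X$. Project them to a large sphere about $o$ and compose with $\psi$, obtaining $g^1,g^2$. Apply Proposition~\ref{prop:limit}, with $n-1$ in place of $n$, to $g^i$, using Remark~\ref{rem:frozen} with $S_0=S_i$. The limit $g^i_\infty$ is as close to $\alpha^i$ as we wish. Each point of its image is the limit of a sequence of vertices, each separated from $1$ by a bounded number of walls with labels in $S_i$. Since $S=S_1\cup S_2$, Lemma~\ref{lem:track}(ii) shows that the two images are disjoint.
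\end{proof}

\appendix
\section{Comparison estimates}\label{App}

For $p\in X\cup\partial X$, let $p(r)$ be the point of the segment or ray from $o$ to $p$ at distance $r$ from $o$, or $p$ itself if $d(o,p)<r$. The metric
$$\bar d(p,p')=\sum_{r=1}^\infty4^{-r}d(p(r),p'(r))$$
induces the cone topology.

\begin{lemma}\label{lem:cat}
Let $q,z,z'\in X$ and put $b=d(z,z')$.
\begin{enumerate}[(i)]
\item If $q'\in[q,z]$ satisfies $d(q',z)=a>0$ and $d(q',z')\geq a+b-\eta$, then $d(q,z')\geq d(q,z)+b-\eta(1+b/a)$.
\item If $d(o,z')\geq d(o,z)+b-\eta$, then $z$ is within $\sqrt{2b\eta}+\eta$ of $[o,z']$.
\item If $z\neq o$ is within $\lambda$ of $[o,z']$, then $\bar d(z,z')=O\big((\lambda+1)/d(o,z)\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We can assume $b>0$. The comparison angle $\vartheta$ at $z$ between $q'$ and $z'$ satisfies $1+\cos\vartheta\leq\eta(a+b)/(ab)$. The comparison angle between $q$ and $z'$ is at least $\vartheta$, so $d(q,z')\geq d(q,z)-b\cos\vartheta$.

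(ii) It suffices to check this in the comparison triangle. If the foot of the altitude from $z$ lies on $[o,z']$, then its length $\lambda$ satisfies $\eta\geq\lambda^2/(2b)$. Otherwise $z$ is within $\eta$ of $o$ or of $z'$.

(iii) By convexity, $d(z(r),z'(r))\leq2\lambda r/d(o,z)$ for $r\leq d(o,z)$. For larger $r$ use the bound $2r$.
\end{proof}

\end{document}
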